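# The almost flat manifold theorem with a single-exponential pinching constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Riemannian $n$-manifold with $|\sec|\cdot\operatorname{diam}^2\le 10^{-1500n}$ is diffeomorphic to an infranilmanifold. The previous explicit constant, due to Buser and Karcher, is $\exp(-\exp(\exp n^2))$. The result also holds for metric connections with torsion. The proof is independent of the Gromov–Ruh theorem and uses neither convergence of manifolds nor elliptic or parabolic estimates.

## 1. Introduction

Manifolds are connected and have dimension $n\ge2$. An *infranilmanifold* is a compact quotient $\Gamma\backslash N$, where $N$ is a simply connected nilpotent Lie group, $F\subset\operatorname{Aut}(N)$ is finite, and $\Gamma\subset N\rtimes F$ is discrete and acts freely. Let $\varepsilon_n$ be the supremum of all $\varepsilon$ such that every closed Riemannian $n$-manifold with $\max|\sec|\cdot\operatorname{diam}^2\le\varepsilon$ is diffeomorphic to an infranilmanifold. The Gromov–Ruh theorem says that $\varepsilon_n>0$.

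### Previous results

- Gromov [Gr] obtained a finite cover by a nilmanifold, with a pinching constant given by a tower of about 200 exponentials.
- Buser and Karcher [BK] obtained this conclusion with the constant $\exp(-\exp(\exp n^2))$. To my knowledge this is the best explicit constant in the literature.
- Ruh [Ru] proved that the manifold itself is an infranilmanifold. Ghanaat [Gh2] extended this to metric connections with torsion, with an effective but unspecified constant.
- Rong [Ro1] gave a new proof by induction on dimension. It uses compactness and gives no value for $\varepsilon_n$.
- Guzhvina [Gu] discussed the problem of finding a better constant and proved $\varepsilon_n\le12/n^2$.

Other work weakens the curvature hypothesis. It treats lower Ricci bounds with non-collapsed universal cover [HKRX, Ro2, W], mixed curvature bounds [Kap, W], and $L^{n/2}$ bounds [CWY]. These proofs either reduce to the Gromov–Ruh theorem or argue by compactness, so they do not improve the bound on $\varepsilon_n$.

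### New results

**Theorem 1.** *A closed Riemannian $n$-manifold $M$ with*
$$\max|\sec_M|\cdot\operatorname{diam}(M)^2\le10^{-1500n}$$
*is diffeomorphic to an infranilmanifold.*

This replaces a triple exponential in $n^2$ by a single exponential in $n$. It improves the constant of [BK] for every $n\ge2$, and it gives Ruh's stronger conclusion. I have not optimized the number 1500.

For a metric connection $\nabla$ with curvature $R$ and torsion $T$, let $\|R\|$ and $\|T\|$ be the suprema of $|R(u,v)w|$ and $|T(u,v)|$ over unit vectors. For the Levi-Civita connection, polarization gives $\|R\|\le6\max|\sec|$. So Theorem 1 follows from the next result.

**Theorem 2.** *Suppose a closed Riemannian $n$-manifold $M$ has a metric connection with*
$$(\|R\|+\|T\|^2)\operatorname{diam}(M)^2\le10^{-1400n}.$$
*Then there is a $1.01$-bi-Lipschitz diffeomorphism from $M$ to an infranilmanifold $\Gamma\backslash N$ whose metric comes from a left-invariant metric on $N$. The group $\Gamma/(\Gamma\cap N)$ embeds in $GL(n,\mathbb Z)$. The cover of $M$ corresponding to $\Gamma\cap N$ has diameter at most $10^{26n}\operatorname{diam}(M)$.*

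The last stage of the proof has a polynomial threshold. A *coframe* is a 1-form $\omega$ with values in $\mathbb R^n$ that is an isomorphism on each tangent space. It defines the metric $|\omega|^2$.

**Theorem 3.** *Let $\omega$ be a smooth coframe on a closed $n$-manifold $\hat M$. Suppose that, in the metric $|\omega|^2$,*
$$\sup_{|u|=|v|=1}|d\omega(u,v)|\cdot\operatorname{diam}(\hat M)\le10^{-6}n^{-2}.$$
*Let a finite group $F$ act freely on $\hat M$, with $a^*\omega=\rho(a)\omega$ for a faithful representation $\rho:F\to O(n)$. Then there is a $1.002$-bi-Lipschitz diffeomorphism from $\hat M/F$ to an infranilmanifold $\Gamma\backslash N$ with a left-invariant metric, under which $\pi_1(\hat M)=\Gamma\cap N$.*

With an unspecified threshold, Theorem 3 goes back to Ruh and Ghanaat [Ru, Gh1, Gh2].

### Method and credit

The use of short loops, their affine holonomy and iterated commutators comes from [Gr, BK], and ultimately from Bieberbach, Frobenius and Zassenhaus. The plan of building an almost closed coframe on a finite cover and then correcting it is that of Ruh and Ghanaat.

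The improvement comes from three steps.

1. We prove a gap for rotation angles without any bound on a nilpotency class (§3).
2. We find $n$ independent almost translations of exponentially bounded length (§4). The pigeonhole principle in $O(k)$ is applied to a $k$-dimensional grid, so $C^{k^2}$ boxes cost only length $C^k$.
3. We correct the coframe by averaging it along its own flows (§6).

Matrix norms are operator norms unless stated otherwise. In §§2–5, $M$ is as in Theorem 2 and is scaled to diameter 1. We fix
$$K=10^{5n},\qquad\delta=K^{-140},\qquad\eta=K^{-31}.$$
Thus $K\ge10^{10}$, $\|R\|\le\delta^2$ and $\|T\|\le\delta$.

## 2. Loops and affine holonomy

Geodesics, exponential maps and parallel transport refer to $\nabla$. Paths are piecewise smooth. For a path $\alpha$, let $|\alpha|$ be its length, $\alpha^{-1}$ its reverse, and $P_\alpha$ the parallel transport from its end to its start.

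Fix $p\in M$ and identify $T_pM=\mathbb R^n$. Loops are based at $p$ and are multiplied by concatenation. Write $(A,a)$ for the Euclidean isometry $x\mapsto Ax+a$, and put $\operatorname{rot}(A,a)=\|A-I\|$. The *affine holonomy* of a loop $g$ is $(A_g,t_g)$, where
$$A_g=P_g,\qquad t_g=\int_0^1P_{g|[0,s]}\,g'(s)\,ds.$$
It respects products and inverses exactly. Put $\operatorname{rot}(g)=\|A_g-I\|$. We have $|t_g|\le|g|$, with equality for geodesic loops.

By following the geodesic $s\mapsto\exp_p(sx)$ and returning to $p$ along a shortest path, we see that
$$\text{for every }x\in\mathbb R^n\text{ there is a loop }g\text{ with }|t_g-x|\le1,\ \ |g|\le|x|+1.\tag{2.1}$$

We write $[g,h]=ghg^{-1}h^{-1}$. The commutator $(C,c)$ of isometries $(A,a)$ and $(B,b)$ satisfies
$$\|C-I\|\le2\|A-I\|\|B-I\|,\qquad c=(A-I)b-(B-I)a+(I-C)(b+Ba).\tag{2.2}$$

Let $\gamma(s)=\exp_x(sv)$, $0\le s\le1$, with $e=\delta|v|\le1/10$. In a parallel frame, the variation field $J$ of $\gamma$ obtained by varying $v$ in the direction $w$ satisfies
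$$J'=Y+T(\gamma',J),\qquad Y'=R(\gamma',J)\gamma',\qquad J(0)=0,\quad Y(0)=w.$$
Hence $|J(s)-sw|\le(e+e^2)\max|J|$, and therefore
$$\|P_\gamma\circ d(\exp_x)_v-I\|\le2\delta|v|.\tag{2.3}$$

Define
$$H(g)=\begin{pmatrix}A_g&\delta t_g\\0&1\end{pmatrix},\qquad X(g)=H(g)-I.$$
Call a loop *short* if its length is at most $K^{100}$. For short loops, $\|H(g)^{\pm1}\|\le1.001$.

**Lemma 2.1.** *To each short loop $\alpha$ one can assign a geodesic loop $\bar\alpha$, its straightening, with the following properties.*

*(a) A geodesic loop is its own straightening. Loops homotopic through short loops have the same straightening. The loop $\alpha$ is homotopic to $\bar\alpha$ through loops of length at most $2|\alpha|$.*

*(b) If $\alpha=g\beta$ with $g$ a geodesic loop, then $\|H(\alpha)-H(\bar\alpha)\|\le2\delta^2|\alpha||\beta|$.*

*(c) We have $\|A_\alpha-A_{\bar\alpha}\|\le2\delta^2|\alpha|^2$ and $|t_\alpha-t_{\bar\alpha}|\le2\delta|\alpha|^2$.*

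*Proof.* By (2.3), on the ball of radius $2K^{100}$ the map $\exp_p$ is a local diffeomorphism that distorts lengths by a factor at most $1.001$. So short loops, and homotopies through short loops, lift to this ball with initial point $0$.

Let $\tilde\alpha$ be the lift of $\alpha$, and set $\bar\alpha(r)=\exp_p(r\tilde\alpha(1))$. The point $\tilde\alpha(1)$ lies in a discrete fibre, so it is constant under homotopies through short loops. Let $\alpha_s$ be the geodesic $r\mapsto\exp_p(r\tilde\alpha(s))$ followed by $\alpha|[s,1]$. This homotopy completes (a).

The matrix $H$ is the holonomy of the connection
$$D_u(Y,f)=(\nabla_uY+\delta fu,\ df(u))$$
on $TM\oplus\mathbb R$. Its curvature sends $(Y,f)$ to $(R(u,v)Y+\delta fT(u,v),0)$, so it has norm at most $2\delta^2$. Its parallel transport along subpaths of $\alpha_s$ has norm at most $1.001$.

In (b), the loop $\alpha_s$ changes only while $s$ runs through $\beta$, and it sweeps out area at most $0.51|\alpha||\beta|$. Integrating the curvature over the homotopy gives (b). Taking $g$ constant gives (c). ∎

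## 3. A gap for rotation angles

We start with an invariant-cone argument of the kind used in hyperbolic dynamics.

**Lemma 3.1.** *Let $S$ be a normal operator on a Euclidean space of dimension $d$, and let $\nu>0$. Suppose $x_0,\dots,x_m$ satisfy $x_m=0$ and*
$$|x_{k+1}-Sx_k|\le\beta_k|Sx_k|+\nu|x_k|,\qquad\beta_k\ge0,\quad\sum\beta_k\le\tfrac1{10}.$$
*Then $|Sx_0|\le1000(d+1)\nu|x_0|$.*

*Proof.* For some $j\in\{1,\dots,d+1\}$, the interval $(100(j-1)\nu,100j\nu)$ contains no singular value of $S$. Put $\mu=100j\nu$. By normality there is an $S$-invariant orthogonal splitting $E_+\oplus E_-$ with $|Sx|\ge\mu|x|$ on $E_+$ and $|Sx|\le(1-1/j)\mu|x|$ on $E_-$.

For $x\ne0$ put $s(x)=|x_-|/|x|$. Then $|s(x)-s(y)|\le2|x-y|/|y|$. If $s=s(x)\le1/2$, then $|Sx|\ge\mu|x|/2$ and
$$s(Sx)\le\frac{(1-1/j)s}{\sqrt{1-s^2+(1-1/j)^2s^2}}\le\frac{(1-1/j)s}{1-s^2/j}\le\Big(1-\frac1{2j}\Big)s.$$
Suppose $x_k\ne0$ and $s(x_k)\le1/2$. Then $|x_{k+1}-Sx_k|\le(\beta_k+\frac1{50j})|Sx_k|$. So $x_{k+1}\ne0$, and
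$$s(x_{k+1})\le\Big(1-\frac1{2j}\Big)s(x_k)+\frac1{25j}+2\beta_k\le\max\{s(x_k),0.08\}+2\beta_k.$$

If $|Sx_0|>10\mu|x_0|$, then $s(Sx_0)\le0.1$. Hence $x_1\neq0$ and $s(x_1)\le0.11+2\beta_0$. By induction, $x_k\ne0$ and $s(x_k)\le0.31$ for all $k\ge1$. This contradicts $x_m=0$. ∎

**Proposition 3.2.** *Let $g,h$ be loops of length at most $K^{38}/2$ with $\operatorname{rot}(g),\operatorname{rot}(h)\le1/200$. Let $(A,a)$ and $(B,b)$ be their affine holonomies. Then*
$$\big|(A-I)\big((A-I)b-(B-I)a\big)\big|\le K^{-61}.\tag{3.1}$$

*Proof.* Put $\Lambda=K^{38}$ and $\kappa=\delta\Lambda$. Let $\mathcal U$ be the set of geodesic loops with length at most $\Lambda$ and $\operatorname{rot}\le1/100$. By Lemma 2.1(c), straightening puts $g,h$ in $\mathcal U$ and changes the left side of (3.1) by at most $\delta\Lambda^2$. Since $K^3\delta\Lambda^2=K^{-61}$, it suffices to prove the bound $2K^2\delta\Lambda^2$ for $g,h\in\mathcal U$.

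Fix $g\in\mathcal U$. For $h\in\mathcal U$ let $h'=\overline{[g,h]}$. By (2.2) and Lemma 2.1(c), $h'\in\mathcal U$. Put $\tilde A=\operatorname{diag}(A,1)$ and $SX=\tilde AX\tilde A^{-1}-X$. The operator $S$ is normal for the Hilbert–Schmidt inner product. We claim that
$$\|X(h')-(SX(h))H(h)^{-1}\|\le50\kappa\|X(h)\|.\tag{3.2}$$

Let $k=\overline{gh}$ and $f=\overline{ghg^{-1}}$, so that $|f|\le4\Lambda$. By Lemma 2.1(a), $\overline{g^{-1}f^{-1}}=k^{-1}$ and $\overline{fh^{-1}}=h'$. Put $x=\|X(h)\|\ge\delta|h|$ and $y=\|X(f)\|\ge\delta|f|$. Lemma 2.1(b) gives
$$\begin{aligned}\|H(g)H(h)-H(k)\|&\le4\kappa x,\\ \|(H(f)H(g))^{-1}-H(k)^{-1}\|&\le10\kappa y,\\ \|H(f)H(h)^{-1}-H(h')\|&\le10\kappa x.\end{aligned}$$
The first two inequalities imply
$$\|X(f)-H(g)X(h)H(g)^{-1}\|\le5\kappa x+11\kappa y.$$
In particular $y\le2x$. Since $\|H(g)^{\pm1}-\tilde A^{\pm1}\|\le\kappa$, we get $\|X(f)-\tilde AX(h)\tilde A^{-1}\|\le30\kappa x$. Now (3.2) follows from the third inequality and the identity $H(f)H(h)^{-1}-I=(X(f)-X(h))H(h)^{-1}$.

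Set $h_0=h$ and $h_{i+1}=h_i'$. By (3.2), $\|X(h_{i+1})\|\le\frac12\|X(h_i)\|$. So $|h_i|\to0$. As $\exp_p$ is injective near $0$, the loop $h_i$ is constant for large $i$.

Apply Lemma 3.1 to the matrices $X(h_i)$ in the Hilbert–Schmidt norm, with
$$d=(n+1)^2,\qquad\nu=50\sqrt{n+1}\,\kappa,\qquad\beta_i=\|H(h_i)^{-1}-I\|\le2^{-i}/50.$$
Since $5\cdot10^4(n+1)((n+1)^2+1)\le K/2$, we obtain in operator norm
$$\|SX(h)\|\le\tfrac12K\kappa\|X(h)\|\qquad\text{for all }h\in\mathcal U.\tag{3.3}$$

By (3.2) and (3.3), $\|X(h')\|\le K\kappa$. Applying (3.3) to $h'$ and reading off the last column gives $|(A-I)t_{h'}|\le K^2\delta\Lambda^2$. Also $\operatorname{rot}([g,h])\le2K\kappa$. So (2.2) and Lemma 2.1(c) give
$$\big|t_{h'}-\big((A-I)b-(B-I)a\big)\big|\le(4K+32)\delta\Lambda^2.$$
The required bound follows. ∎

The next lemma shows that an isometry with a nontrivial rotation has two conjugates for which the expression in (3.1) is large.

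**Lemma 3.3.** *Let $z=(A,a)$ be an isometry of a Euclidean space of dimension at most $n$, with $\theta=\operatorname{rot}(z)>0$. Choose a unit vector $u$ with $|(A-I)u|=\theta$. Suppose that $|z(x_*)-x_*|\le(\lambda-1)\theta$, and that isometries $y_0,\dots,y_n$ satisfy*
$$|y_j(0)-x_*-10^j\lambda u|\le1.$$
*Write $y_j^{-1}zy_j=(I+B_j,t_j)$. Then $|t_j|\le2\cdot10^j\lambda\theta$ for all $j$, and for some $i<j$,*
$$|B_i(B_it_j-B_jt_i)|\ge\lambda\theta^3.$$

*Proof.* Write $y_j=(U_j,x_j)$. Put $s=\lambda\theta$ and $u_j=U_j^{-1}(A-I)u/\theta$. Each $B_j$ is normal and has norm $\theta$. The vector $u_j$ is a unit eigenvector of $B_j^*B_j$ with eigenvalue $\theta^2$. Since $t_j=U_j^{-1}(z(x_j)-x_j)$, we have
$$|t_j-10^jsu_j|\le s.$$
This gives the first assertion.

If the second assertion fails, then for all $i<j$,
$$\theta^2|\langle u_i,t_j\rangle|\le|B_i^*B_it_j|=|B_i^2t_j|\le\theta^2|t_i|+\theta^2s.$$
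Hence $|\langle u_i,u_j\rangle|\le(10^i+3)10^{-j}\le4\cdot10^{i-j}$. In each row of the Gram matrix of $u_0,\dots,u_n$, the absolute values of the off-diagonal entries then sum to at most $8/9$. So these $n+1$ vectors are linearly independent, which is impossible. ∎

**Proposition 3.4 (gap).** *If $|z|\le K^6$ and $\operatorname{rot}(z)\le1/200$, then $\operatorname{rot}(z)\le\eta$.*

*Proof.* Suppose $\theta=\operatorname{rot}(z)>K^{-31}$. Apply Lemma 3.3 to the affine holonomy of $z$, with $x_*=0$ and $\lambda=2K^{37}$. By (2.1), the $y_j$ can be taken to be the holonomies of loops $g_j$ of length at most $10^n\lambda+1$.

The loops $g_j^{-1}zg_j$ have rotation $\theta$ and length at most $K^{38}/2$. For two of them the left side of (3.1) is at least $\lambda\theta^3>K^{-56}$. This contradicts Proposition 3.2. ∎

## 4. Almost translations in every direction

Call a loop an *almost translation* if its rotation is at most $\eta$. Let $w=h_1^{\pm1}\cdots h_J^{\pm1}$ be a word in almost translations whose number of letters and total length are both at most $K^{15}$. Every initial subword has rotation at most $J\eta$, so
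$$\operatorname{rot}(w)\le K^{-16},\qquad\Big|t_w-\sum\pm t_{h_i}\Big|\le K^{-1}.\tag{4.1}$$

Put $r_j=10^jK^4$. A *ladder* is a sequence of geodesic almost translations $b_1,\dots,b_m$ whose vectors $v_j=t_{b_j}$ satisfy
$$|v_j|\le3r_j,\qquad\operatorname{dist}\big(v_j,\operatorname{span}(v_1,\dots,v_{j-1})\big)\ge r_j/2.$$
The empty ladder is allowed. Fix a ladder with $m$ maximal, and let $V=\operatorname{span}(v_1,\dots,v_m)$.

If $v=\sum c_jv_j$, then $|c_mv_m|\le6|v|$, and so $|v-c_mv_m|\le7|v|$. By induction,
$$\sum|c_j||v_j|\le7^n|v|.\tag{4.2}$$
Rounding each $c_j$ to a nearest integer $k_j$ gives
$$\Big|v-\sum k_jv_j\Big|\le r_{m+1}/6,\qquad\sum|k_j||v_j|\le2\cdot7^n|v|.\tag{4.3}$$

**Proposition 4.1.** *We have $m=n$.*

*Proof.* Suppose $m<n$. Let $\Pi$ be the orthogonal projection onto $W=V^\perp$, and put $r=r_{m+1}\le10^nK^4$. We show that loops act approximately on $W$ by isometries of bounded order. A quantitative form of the classical Jordan–Schur commutator argument then gives a contradiction.

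**Step 1. An almost translation $h$ with $|h|\le r$ satisfies $|\Pi t_h|\le K^{-6}$.**

Otherwise there is a positive integer $q\le2rK^6$ with $r\le q|\Pi t_h|\le2r$. Apply (4.3) to $v=q(I-\Pi)t_h$, and put
$$w=h^qb_1^{-k_1}\cdots b_m^{-k_m}.$$
Its length and its number of letters are at most $(1+2\cdot7^n)\,2r^2K^6\le K^{15}$. By (4.1) and Lemma 2.1(c),
$$\operatorname{rot}(\bar w)\le2K^{-16},\qquad|t_{\bar w}-q\Pi t_h|\le r/6+1.$$
Thus $|\bar w|\le3r$ and $\operatorname{dist}(t_{\bar w},V)\ge r/2$. By Proposition 3.4, $\bar w$ is an almost translation. It extends the ladder, contradicting maximality.

**Step 2. The approximate action on $W$.**

Let $|g|\le K^4$. Then $gb_jg^{-1}$ is an almost translation of length at most $r$, and its vector is within $\eta K^4$ of $A_gv_j$. Step 1 gives
$$|\Pi A_gv_j|\le2K^{-6}\le K^{-10}|v_j|.$$
By (4.2), $\|\Pi A_g(I-\Pi)\|\le7^nK^{-10}$. The same holds for $g^{-1}$. So $A_g$ is within $7^nK^{-10}$ of its block-diagonal part with respect to $V\oplus W$.

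Let $D_g\in O(V)\times O(W)$ be the orthogonal polar factor of that part. Then $\|A_g-D_g\|\le K^{-9}$. Define an isometry of $W$ by
$$\hat g=(D_g|_W,\ \Pi t_g).$$

Call two isometries *$e$-close* if their linear parts and their translation parts each differ by at most $e$. Put $\xi=K^{-4}$. We have the following fact.

(∗) *If $w$ is a word in loops, with at most $K$ letters and total length at most $K^4$, then $\hat w$ is $\xi$-close to the same word in the isometries $\hat g$.*

To see this, compare the word in the $(A_g,t_g)$ with the word in the $(D_g,t_g)$. The linear parts of corresponding initial subwords differ by at most $K^{-8}$. Hence the translation parts differ by at most $K^{-4}$. The second word descends under $\Pi$ to the word in the $\hat g$. Together with $\|A_w-D_w\|\le K^{-9}$, this proves (∗).

**Step 3. Bounded order.**

Let $|z|\le K^3$ and write $\hat z=(U,t)$. Dirichlet's approximation theorem, applied to the arguments of the eigenvalues of $A_z$, gives an integer $1\le q\le1300^n\le K$ with $\operatorname{rot}(z^q)\le1/200$. By Proposition 3.4, Step 1 and (∗), $\hat z^q$ is $2\xi$-close to the identity. This has two consequences.

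(i) *If $\operatorname{rot}(\hat z)\le1/K$, then $\hat z$ is $4\xi$-close to the identity.* Indeed, $G=\sum_{i=0}^{q-1}U^i$ satisfies $\|G-qI\|\le q/2$, so $\|G^{-1}\|\le2$. Also $\hat z^q=(I+G(U-I),Gt)$.

(ii) *There is $x_*\in W$ with $|x_*|\le K|t|$ and $|\hat z(x_*)-x_*|\le2\xi$.* Take $x_*=\frac1q\sum_{i=0}^{q-1}\hat z^i(0)$.

**Step 4. A first small rotation of $W$.**

Let $k=\dim W\ge1$. By volume comparison in the normed space $\operatorname{End}(W)$, the group $O(W)$ is covered by at most $201^{k^2}$ sets of diameter at most $1/50$. The grid $4\cdot\{0,1,\dots,201^k\}^k\subset W$ has more points than this. To each grid point assign a loop by (2.1). These loops have length at most $K/2$.

For two different grid points, the assigned loops $g,g'$ have $D_g|_W$ and $D_{g'}|_W$ in the same set. Put $z_0=g^{-1}g'$. By (∗),
$$|z_0|\le K,\qquad\operatorname{rot}(\hat z_0)\le1/30,\qquad|\Pi t_{z_0}|\ge1.$$
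By (i), $\operatorname{rot}(\hat z_0)>1/K$.

**Step 5. Descent.**

We construct loops $z_l$ for $0\le l\le5n$ with
$$|z_l|+6K^2\le7\cdot4^lK^2,\qquad|\Pi t_{z_l}|\le K,\qquad\frac1K<\operatorname{rot}(\hat z_l)\le\frac{10^{-l}}{30}.\tag{4.4}$$
The first bound implies $|z_l|\le K^3$, so Step 3 applies throughout. The last condition is impossible for $l=5n$, so the construction will finish the proof.

Step 4 gives $z_0$. Given $z=z_l$ with $l<5n$, put $\theta=\operatorname{rot}(\hat z)$. Apply Lemma 3.3 to $\hat z$, with $\lambda=2$ and with $x_*$ from (ii). By (2.1), we may take $y_j=\hat g_j$ with $|g_j|\le2K^2$. The conjugates $(I+B_j,t_j)$ satisfy $|t_j|\le10^n$, and for some $i<j$,
$$|B_it_j-B_jt_i|\ge2\theta^2>2K^{-2}.$$
By (2.2), the commutator $(C,c)$ of these two conjugates satisfies
$$\|C-I\|\le2\theta^2,\qquad|c|\le4\cdot10^n,\qquad|c|+2\cdot10^n\|C-I\|>2K^{-2}.$$
In particular, $(C,c)$ is not $5\xi$-close to the identity.

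Set $z_{l+1}=[g_i^{-1}zg_i,\ g_j^{-1}zg_j]$. Its length is at most $4|z|+16K^2$. By (∗), $\hat z_{l+1}$ is $\xi$-close to $(C,c)$. This gives the first two bounds in (4.4), and also
$$\operatorname{rot}(\hat z_{l+1})\le2\theta^2+\xi\le3\theta^2\le\theta/10.$$
Finally, $\hat z_{l+1}$ is not $4\xi$-close to the identity, so (i) gives $\operatorname{rot}(\hat z_{l+1})>1/K$. ∎

**Corollary 4.2.** *For every loop $g$ with $|g|\le K^6/2$ there is a loop $g'$ with $|g'|\le K^5$ and $\|A_g-A_{g'}\|\le\eta$.*

*Proof.* Apply (4.3) to $v=t_g$. Put $w=b_1^{k_1}\cdots b_n^{k_n}$ and $g'=\overline{w^{-1}g}$. By (4.1) and Lemma 2.1(c),
$$|g'|=|t_{g'}|\le r_{n+1}/6+2\le K^5,\qquad\|A_g-A_{g'}\|\le2K^{-16}.$$
Now apply Proposition 3.4 to $g^{-1}g'$. ∎

## 5. An almost closed coframe on a finite cover

### The finite group

Put $L=K^5$. If $g,h$ are loops of length at most $100L$, then by Proposition 3.4 the number $\|A_g-A_h\|$ is either at most $\eta$ or greater than $1/200$. So the first alternative is an equivalence relation. Let $F$ be the set of its classes $[g]$. It is finite because $O(n)$ is compact.

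By Corollary 4.2, each $a\in F$ has a representative $g_a$ with $|g_a|\le L$. Define $ab=[g_ag_b]$. Since $2\eta<1/200$, we have $[gh]=[g][h]$ whenever $|g|+|h|\le100L$. Hence $F$ is a group. The map $\rho_0(a)=A_{g_a}$ has *defect*
$$\max_{a,b}\|\rho_0(ab)-\rho_0(a)\rho_0(b)\|\le\eta.$$

There is a homomorphism $\rho:F\to O(n)$ within $2\eta$ of $\rho_0$. This is the stability theorem of Grove–Karcher–Ruh and Kazhdan [GKR, Kaz]. We recall the proof to confirm the constant.

Suppose $\rho_0$ has defect $e\le10^{-3}$. Put $w(a,b)=\rho_0(ab)\rho_0(b)^{-1}$, and let $u(a)$ be its average over $b$. Both are within $e$ of $\rho_0(a)$. Since $w(aa',b)=w(a,a'b)w(a',b)$, the difference
$$u(aa')-u(a)u(a')=\operatorname{avg}_b\big(w(a,a'b)-u(a)\big)\big(w(a',b)-u(a')\big)$$
has norm at most $4e^2$. Also $u(1)=I$ and $u(a^{-1})=u(a)^*$. So the orthogonal polar factor $\rho_1(a)$ of $u(a)$ is within $4e^2$ of $u(a)$. Thus $\rho_1$ is within $e+4e^2$ of $\rho_0$ and has defect at most $16e^2$. Iterating gives $\rho$.

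The representation $\rho$ is faithful, because distinct classes are $1/200$-separated. It satisfies
$$\|\rho([g])-A_g\|\le3\eta\qquad\text{for }|g|\le100L.\tag{5.1}$$

### The cover

For $x\in M$ choose a shortest path $\sigma_x$ from $p$ to $x$. For a path $\alpha$ from $x$ to $y$ with $|\alpha|\le10L$, put $\psi(\alpha)=[\sigma_x\alpha\sigma_y^{-1}]$. This is multiplicative under subdivision, so it extends multiplicatively to all paths.

Sufficiently small closed paths have holonomy within $\eta$ of the identity, so $\psi=1$ on them. Subdividing a homotopy into small squares shows that $\psi$ is homotopy invariant. We obtain a homomorphism $\psi:\pi_1(M,p)\to F$. It is onto because $\psi(g_a)=a$.

Let $\hat M$ be the cover corresponding to $\ker\psi$, with the lifted metric and connection and a base point over $p$. Denote by $(x,a)$ the endpoint of the lift of $g_a\sigma_x$. Each point of $\hat M$ has this form exactly once, and $F$ acts by $b(x,a)=(x,ba)$. Hence
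$$\operatorname{diam}\hat M\le2L+2.\tag{5.2}$$

### The coframe

Define linear isometries $s_{(x,a)}=\rho(a)P_{\sigma_x}:T_{(x,a)}\hat M\to\mathbb R^n$. The field $s$ is $F$-equivariant. It is measurable, since it is continuous away from the preimage of the Riemannian cut locus of $p$.

If $\alpha$ runs from $x$ to $y$, its lift starting at $(x,a)$ ends at $(y,a\psi(\alpha))$. So (5.1) shows that, for any path $\gamma$ of length at most 1 in $\hat M$ from a point $y$ to a point $x$,
$$\|s_yP_\gamma-s_x\|\le3\eta.\tag{5.3}$$

Choose a smooth $\chi:[0,\infty)\to[0,1]$ that equals 1 on $[0,\frac12]$, is supported in $[0,1)$, and has $|\chi'|\le3$. For $x,y\in\hat M$, let $\mathcal G(y,x)$ be the finite set of geodesics from $y$ to $x$ of length less than 1. Set
$$\Theta(x)=\int_{\hat M}\sum_{\gamma\in\mathcal G(y,x)}\chi(|\gamma|)\,dy,\qquad\omega_x=\frac1{\Theta(x)}\int_{\hat M}\sum_{\gamma\in\mathcal G(y,x)}\chi(|\gamma|)\,s_yP_\gamma\,dy.$$
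By (2.3), these geodesics depend locally smoothly on their endpoints. So $\omega$ is smooth. It is equivariant, and $\|\omega_x-s_x\|\le3\eta$ by (5.3). In particular, it is a coframe.

We estimate its derivative. For fixed $y$, (2.3) shows that the $x$-derivative of $\chi(|\gamma|)$ has norm at most 4. The covariant $x$-derivative of $P_\gamma$ is the integral of the curvature along the variation, so it has norm at most $2\delta^2$. Reversing the geodesics and applying the area formula to $\exp_x$ gives
$$\int\#\mathcal G(y,x)\,dy\le2^n\operatorname{vol}(B^n),\qquad\Theta(x)\ge4^{-n}\operatorname{vol}(B^n),$$
where $B^n$ is the Euclidean unit ball. Now
$$\nabla\omega=\frac1\Theta\int\sum_\gamma\Big(d\big(\chi(|\gamma|)\big)\otimes(s_yP_\gamma-\omega_x)+\chi(|\gamma|)\,s_y\nabla P_\gamma\Big)\,dy,$$
so $\|\nabla\omega\|\le24\cdot8^n\eta+2\delta^2$. Since $d\omega(u,v)=(\nabla_u\omega)v-(\nabla_v\omega)u+\omega(T(u,v))$, we conclude that
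$$|d\omega(u,v)|\le K^{-30}|\omega(u)||\omega(v)|.\tag{5.4}$$

### Proof of Theorem 2, assuming Theorem 3

By (5.2), the diameter of $\hat M$ in the metric $|\omega|^2$ is at most $3K^5$. Since $3K^{-25}\le10^{-6}n^{-2}$, (5.4) shows that Theorem 3 applies. Together with $\|\omega-s\|\le3\eta$, it gives the $1.01$-bi-Lipschitz diffeomorphism. The bound on the diameter of the cover follows from (5.2).

The last assertion is standard. A finite-order automorphism of $N$ that is trivial on $N/[N,N]$ is unipotent, hence trivial. So $F\cong\Gamma/(\Gamma\cap N)$ acts faithfully on $N/[N,N]$. It preserves the image of $\Gamma\cap N$, which is a lattice there by Malcev's theory [Ra, Ch. II]. Thus $F$ embeds in $GL(n,\mathbb Z)$. ∎

## 6. Proof of Theorem 3

This section is independent of §§2–5. Put
$$\tau=10^{-5}n^{-2},\qquad r=20n,$$
so that $n\tau r=2\cdot10^{-4}$.

For a coframe $\omega$ and $v\in\mathbb R^n$, let $E_v$ be the vector field with $\omega(E_v)=v$. The *structure function* of $\omega$ is
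$$c_x(u,v)=\omega_x([E_u,E_v])=-d\omega_x(E_u,E_v).$$
It takes values in the space of bilinear maps, which carries the operator norm. For a function $f$ on $\hat M$ with values in a normed space, write $\|f\|=\sup_x\|f_x\|$ and $\operatorname{osc}f=\sup_{x,y}\|f_x-f_y\|$.

### One averaging step

**Lemma 6.1.** *Let $\omega$ be a smooth equivariant coframe with diameter at most 2 and $\|c\|\le\tau$. Put $\epsilon=\operatorname{osc}c$. Then there is a smooth equivariant coframe $\omega'=U\omega$, with structure function $c'$, such that*
$$\|U-I\|\le60n\epsilon,\qquad\operatorname{osc}c'\le\epsilon/2,\qquad\|c'-c\|\le2\epsilon.$$

*Proof.* **Construction.** Let $\varphi_v$ be the time-one flow of $E_v$, and write $\varphi_v^*\omega=Q_v\omega$. By Cartan's formula, $Q_v(x)$ is the value at $s=1$ of the solution of
$$Q'=-c_{\varphi_{sv}(x)}(v,Q\,\cdot),\qquad Q(0)=I.$$
For $|v|\le r$, Gronwall's inequality gives
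$$\|Q_v-I\|\le2\tau r,\qquad\operatorname{osc}Q_v\le2r\epsilon.\tag{6.1}$$

Write $\operatorname{avg}_v$ for the Lebesgue average over the ball $B_r\subset\mathbb R^n$. Let $Z$ be the mean of the matrix function $\operatorname{avg}_vQ_v$ over $\hat M$, with respect to the volume of $|\omega|^2$. Define
$$\omega'=Z^{-1}\operatorname{avg}_v\varphi_v^*\omega=U\omega,\qquad U=Z^{-1}\operatorname{avg}_vQ_v.$$
For $a\in F$ we have $a\circ\varphi_v=\varphi_{\rho(a)v}\circ a$. It follows that $\operatorname{avg}_v\varphi_v^*\omega$ is equivariant and that $Z$ commutes with $\rho(F)$. So $\omega'$ is equivariant.

By (6.1), both $\|U-I\|$ and $\operatorname{osc}U$ are at most $3r\epsilon=60n\epsilon$. Since $\epsilon\le2\tau$, the matrices $G_v=Q_vU^{-1}$ satisfy
$$\|G_v-I\|\le10\tau r,\qquad\operatorname{osc}G_v\le6r\epsilon.\tag{6.2}$$
Pullback commutes with $d$ and $Z$ is constant, so
$$c'_x(u,w)=Z^{-1}\operatorname{avg}_v\,c_{\varphi_v(x)}\big(G_v(x)u,G_v(x)w\big).\tag{6.3}$$
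In particular $\|c'\|\le2\tau$.

**Mixing.** Put $\Phi_x(v)=\varphi_v(x)$. Let $\mu_x$ be the image under $\Phi_x$ of normalized Lebesgue measure on $B_r$. We claim that any two measures $\mu_x,\mu_y$ dominate a common measure of mass at least $3/4$.

The vector $\omega((d\Phi_x)_vw)$ is the value at $s=1$ of the solution of $J'=w-c_{\varphi_{sv}(x)}(v,J)$ with $J(0)=0$. Hence
$$\|\omega\circ d\Phi_x-I\|\le2\tau r\quad\text{on }B_r.\tag{6.4}$$
Join $x$ to $y$ by a smooth path $x_s$ of length at most 2. The condition that $\Phi_{x_s}(v_s)$ be constant in $s$ is an ordinary differential equation for $v_s$. By (6.1) and (6.4), its solutions satisfy $|v_s'|\le1.01|x_s'|$. So its flow gives a smooth embedding $\Psi:B_{r-3}\to B_r$ with $\Phi_y\circ\Psi=\Phi_x$.

By (6.4), the Jacobian of $\Psi$ is at least $\big(\frac{1-2\tau r}{1+2\tau r}\big)^n\ge1-4n\tau r$. Thus $\mu_x$ and $\mu_y$ have common mass at least
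$$(1-4n\tau r)(1-3/r)^n\ge3/4.$$
This proves the claim. Consequently, for every continuous $f$,
$$\operatorname{osc}\big(\operatorname{avg}_vf\circ\varphi_v\big)\le\tfrac14\operatorname{osc}f.\tag{6.5}$$

**Oscillation of $c'$.** Let $c_*$ be one value of $c$, and put $f=c-c_*$. Then $\|f\|\le\epsilon$. Split the integrand in (6.3) as
$$c_*(G_v\cdot,G_v\cdot)+f_{\varphi_v(x)}+\big(f_{\varphi_v(x)}(G_v\cdot,G_v\cdot)-f_{\varphi_v(x)}\big).$$
By (6.2) and (6.5), the averages of the three terms have oscillation at most $13\tau r\epsilon$, $\epsilon/4$ and $42\tau r\epsilon$, respectively. Since $\|Z^{-1}\|\le1.001$, we get $\operatorname{osc}c'\le\epsilon/2$.

**Mean of $c'$.** Put $Y=U-I$. Evaluating $d(\omega'-\omega)=d(Y\omega)$ on $E_u,E_w$ gives
$$c(u,w)-c'(Uu,Uw)=E_u(Yw)-E_w(Yu)-Yc(u,w).$$
Take $u,w$ of unit length. Then $|\operatorname{div}E_u|=|\operatorname{tr}c(u,\cdot)|\le n\tau$, and likewise for $E_w$. By integration by parts, the mean of the right side has norm at most $(2n+1)\tau\cdot3r\epsilon$. Also $|c'(Uu,Uw)-c'(u,w)|\le13\tau r\epsilon$.

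So the mean of $c'-c$ has norm at most $(6n+16)\tau r\epsilon\le\epsilon/2$. Since $\operatorname{osc}(c'-c)\le3\epsilon/2$, we obtain $\|c'-c\|\le2\epsilon$. ∎

### The limit coframe

Scale the coframe $\omega_0=\omega$ of Theorem 3 to diameter 1. Then $\|c_0\|\le\tau/10$. Apply Lemma 6.1 repeatedly to obtain $\omega_{k+1}=U_k\omega_k$. By induction,
$$\operatorname{osc}c_k\le2^{-k}\tau/5,\qquad\|c_k\|\le9\tau/10,\qquad\sum_{i<k}\|U_i-I\|\le24n\tau.$$
All the metrics $|\omega_k|^2$ are therefore $1.001$-bi-Lipschitz to $|\omega_0|^2$, and the iteration can always continue.

The $\omega_k$ converge uniformly to a continuous equivariant coframe $\omega_\infty$. The $c_k$ converge uniformly to a constant skew bilinear map on $\mathbb R^n$, which we denote by $[\cdot,\cdot]$. It has norm at most $\tau$ and is $\rho(F)$-equivariant.

Define 2-forms by $\beta_k(\zeta,\zeta')=[\omega_k\zeta,\omega_k\zeta']$. Then $\Omega_k=d\omega_k+\beta_k$ tends to zero uniformly. So $d\beta_k=d\Omega_k$ tends to zero as a distribution. On the other hand, in the frame dual to $\omega_k$,
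$$d\beta_k(E_u,E_v,E_w)=-\sum_{\rm cyclic}[c_k(u,v),w],$$
which converges uniformly to $-\sum_{\rm cyclic}[[u,v],w]$. Hence the Jacobi identity holds.

Let $\mathfrak n=(\mathbb R^n,[\cdot,\cdot])$, and let $N$ be the simply connected Lie group with this Lie algebra. Let $\vartheta$ be its left Maurer–Cartan form, and give $N$ the metric $|\vartheta|^2$. Through $\rho$, the group $F$ acts on $N$ by isometric automorphisms.

### The developing map

Let $\tilde M$ be the universal cover of $\hat M$. For a path $\alpha$ in $\tilde M$ starting at a fixed base point, and for $k\le\infty$, solve $\vartheta(h')=\omega_k(\alpha')$ with $h(0)=1$ in $N$. As $k\to\infty$, these solutions converge to the solution for $\omega_\infty$.

Fix a piecewise smooth homotopy with fixed endpoints. Along it, the solutions stay in a compact subset of $N$ independent of $k$. The form $\Omega_k$ is the curvature of the connection $\omega_k$. So the variation of $h(1)$ along the homotopy is $O(\|\Omega_k\|)$, which tends to zero. For $k=\infty$, the point $h(1)$ therefore depends only on the endpoint of $\alpha$.

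This defines $f:\tilde M\to N$. It has continuous partial derivatives, and $f^*\vartheta=\omega_\infty$. Thus $f$ is a $C^1$ local diffeomorphism that preserves the lengths defined by $\omega_\infty$. Since $\tilde M$ is complete, $f$ is a covering map, and hence a $C^1$ diffeomorphism.

Let $\gamma\in\Gamma=\pi_1(\hat M/F)$ project to $a\in F$. Then $(f\gamma f^{-1})^*\vartheta=\rho(a)\vartheta$. So $f\gamma f^{-1}$ is the automorphism defined by $a$, followed by a left translation. This embeds $\Gamma$ in $N\rtimes F$, and $\Gamma_0=\Gamma\cap N$ equals $\pi_1(\hat M)$.

We obtain a $1.001$-bi-Lipschitz $C^1$ diffeomorphism $\hat M/F\to\Gamma\backslash N$. A sufficiently $C^1$-close smooth map is a $1.002$-bi-Lipschitz diffeomorphism.

### Nilpotency

It remains to prove that $\mathfrak n$ is nilpotent. We use the shortest-element argument of Zassenhaus and Kazhdan–Margulis.

The left-trivialized differential of $\exp:\mathfrak n\to N$ is
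$$D(v)=\frac{1-e^{-\operatorname{ad}v}}{\operatorname{ad}v},\qquad\text{and}\qquad\|D(v)-I\|\le\tau|v|\quad\text{for }|v|\le100.$$
Hence the set $\Sigma=\{v:|v|\le7,\ \exp v\in\Gamma_0\}$ is finite.

This set spans $\mathfrak n$. Indeed, let $|x|=4$. There is a path of length at most 2 from $\exp x$ to $\Gamma_0$. Lifting it through $\exp$ gives $v\in\Sigma$ with $|v-x|\le3$, and then $v\notin x^\perp$.

For $|x|,|y|\le8$, solve
$$D(w(s))\,w'(s)=D(y+s(x-y))(x-y),\qquad w(0)=0,$$
and put $w=w(1)$. Then
$$\exp w=\exp(-y)\exp x,\qquad|w-(x-y)|\le\tfrac12|x-y|.\tag{6.6}$$
The differential equation descends to the quotient of $\mathfrak n$ by any ideal $\mathfrak a$. In the quotient norm, the bracket still has norm at most $\tau$. So the inequality in (6.6) holds in $\mathfrak n/\mathfrak a$ too. In particular, $w\in\mathfrak a$ implies $x-y\in\mathfrak a$.

Let $\mathfrak a$ be a proper ideal, and let $v$ be a shortest element of $\Sigma\setminus\mathfrak a$. For $u\in\Sigma$, apply (6.6) with $x=e^{\operatorname{ad}u}v$ and $y=v$. Then
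$$\exp w=\exp(-v)\exp(u)\exp(v)\exp(-u)\in\Gamma_0,\qquad|w|\le21\tau|v|<|v|.$$
By minimality $w\in\mathfrak a$, so $(e^{\operatorname{ad}u}-1)v=D(-u)[u,v]$ lies in $\mathfrak a$. The operator $D(-u)$ is invertible and preserves $\mathfrak a$. Hence $[u,v]\in\mathfrak a$.

Since $\Sigma$ spans $\mathfrak n$, the image of $v$ is a nonzero central element of $\mathfrak n/\mathfrak a$. Every nonzero quotient of $\mathfrak n$ thus has nonzero centre, so $\mathfrak n$ is nilpotent. This proves Theorem 3, and with it Theorems 2 and 1. ∎

## 7. What remains open

Theorem 1 and [Gu] give
$$10^{-1500n}\le\varepsilon_n\le12/n^2.$$
I do not know whether $\varepsilon_n$ has a polynomial lower bound.

The bound on the diameter of the cover in Theorem 2 cannot be made polynomial, even for flat manifolds. By Landau's theorem, some permutation of $n-1$ coordinates has order $q=e^{(1+o(1))\sqrt{n\log n}}$. Let it act on a very small cubical torus, and form the mapping torus over a circle of length 1. This flat manifold has diameter at most 1, while its holonomy cover has diameter at least $q/2$. A polynomial bound for $\varepsilon_n$ would therefore need an argument that does not rely on the diameter of this cover.
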